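# The homology of finite subset spaces and unordered configuration spaces at every prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\exp_nX$ be the space of nonempty subsets of $X$ with at most $n$ elements. For every connected finite complex $X$ and every prime $p$, we compute $H_*(\exp_nX;\mathbb F_p)$ by an explicit complex built from the cohomology ring of $X$. For spheres and suspensions at all primes, and for all $X$ at the prime 2, we obtain a closed formula. The same method computes the odd-primary homology of the unordered configuration spaces of even-dimensional manifolds from the cup product. This is the case left open by Bödigheimer–Cohen–Taylor, Félix–Thomas and Knudsen. Applications include the odd-primary Betti numbers of all torus braid groups, the integral homology of $\exp_nS^2$, and an improved connectivity theorem.

## 1. Introduction

### 1.1. Previous results

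**Finite subset spaces.** Tuffley computed the homology of $\exp_nX$ when $X$ is a graph [Tu1]. He also computed the rational homology of $\exp_nS^2$, its integral homology for $n\le5$, and the cohomology of $\exp_3$ of a closed orientable surface [Tu2]. Mostovoy [Mo] found the rational homology of $\exp_nS^d$ and described its integral homology in the top $d$ degrees.

For general $X$ there are results on rational homotopy [FTa2] and a formula for the Euler characteristic [Ta]. Mostovoy and Sadykov [MS] proved that $\exp_nX$ is $(n+d-3)$-connected if $X$ is $(d-1)$-connected. To my knowledge, the mod $p$ homology for all $n$ was not known for any sphere of dimension at least 2.

**Configuration spaces.** Let $C_n(M)$ be the space of $n$-element subsets of a $d$-manifold $M$. Bödigheimer, Cohen and Taylor [BCT] computed its homology over $\mathbb F_2$, and over every field when $d$ is odd. For even $d$, Félix–Thomas [FTh] and Knudsen [Kn] computed the rational homology from the cup product. Félix and Tanré [FTa1] also treat primes $p>n$.

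For even $d$ and odd $p$ in general, results were confined to special cases. These include:

- Euclidean spaces [Co], the 2-sphere [Sa], and once-punctured orientable surfaces [BS];
- small numbers of points [BHK, CZ, Zh];
- the closed torus for $n<2p$, and in part for $n=2p$, by Idrissi and Roca i Lucio [IR].

The last two authors have also constructed point-set chain models for parallelizable manifolds; see the introduction of [IR].

### 1.2. Notation

Let $k=\mathbb F_p$. Our objects are bigraded by *weight* and *degree*, which Poincaré series record by $z$ and $q$. Signs depend only on degree. Tor groups carry the total degree. The variable $t$ has bidegree $(1,0)$.

For $p$ odd and a nonnegatively graded vector space $V$, let
$$D(V)=\operatorname{Sym}(V_0)\otimes\Lambda(V_{\rm odd})\otimes\Gamma(V_{{\rm even}>0})$$
be the free divided power algebra on $V$.

For $m\ge1$, let $\mathcal I_m$ be the usual index set for the generators of $H^*(K(\mathbb Z,m);k)$. It consists of the empty sequence, with length $\ell=0$ and degree $m$, and the following sequences of length $\ell\ge1$.

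- For $p=2$: sequences $I=(s_1,\dots,s_\ell)$ with $s_r\ge2s_{r+1}$, $s_\ell\ge2$ and $s_1<m+\sum_{r\ge2}s_r$. Put $\deg I=m+\sum s_r$.
- For $p$ odd: sequences $I=(\eta_1,s_1,\dots,\eta_\ell,s_\ell)$ with $\eta_r\in\{0,1\}$, $s_r\ge ps_{r+1}+\eta_{r+1}$, $s_\ell\ge1$ and $2s_1<m+\sum_{r\ge2}(2(p-1)s_r+\eta_r)$. Put $\deg I=m+\sum(2(p-1)s_r+\eta_r)$.

Let $\mathcal G_m$ be the set of pairs $g=(I,j)$ with $I\in\mathcal I_m$ and $j\ge0$. We require $j=0$ if $m=1$, or if $p$ and $\deg I$ are both odd. Let $\mathcal G_m^+$ be the subset where $I$ is nonempty. To $g$ attach the numbers
$$w=p^{\ell+j},\qquad i=p^j\deg I,\qquad h=\begin{cases}2&i\text{ odd},\\p&i\text{ even},\end{cases}$$
and the series
$$A_g=\frac{1-(z^wq^i)^h}{1-z^wq^i},\qquad B_g=\frac{1+z^{2w}q^{i+1}}{1-z^{2hw}q^{hi+2}},\qquad B'_g=\frac{1+z^{(h+1)w}q^{hi+1}}{1-z^{2hw}q^{hi+2}}.$$

Finally, let $u$ have bidegree $(w,i)$. Let $L_g$ be the free $k[t,u]/(u^h)$-module on $\tau_0,\tau_1,\dots$, with differential
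$$\partial\tau_{2r+1}=t^wu\,\tau_{2r},\qquad \partial\tau_{2r+2}=(t^wu)^{h-1}\tau_{2r+1}.$$
Here $\tau_0$ has bidegree $(0,0)$, and $\partial$ preserves weight and lowers degree by one. Each value of $w$ occurs finitely often in $\mathcal G_m$, so the infinite products below are finite in each weight.

### 1.3. Results

Let $X$ be a connected finite CW complex. Let $\mathcal G(X)$ be the disjoint union of $\dim H_m(X;k)$ copies of $\mathcal G_m$ for each $m\ge1$, and define $\mathcal G^+(X)$ likewise.

For $p$ odd, put $V=\tilde H_*(X;k)$ in weight 1, and let $W=\{x':x\in V\}$ be a second copy in weight 2. Let $\delta:V\to V\otimes V\to D(V)$ be the reduced coproduct followed by multiplication. The rule $x'\mapsto tx-\delta x$ defines a map of divided power algebras $D(W)\to D(V)[t]$. Set
$$\mathcal M_X=\Big(D(V)[t]\otimes^{\mathbb L}_{D(W)}k\Big)\otimes\bigotimes_{g\in\mathcal G^+(X)}L_g\quad(p\text{ odd}),\qquad \mathcal M_X=\bigotimes_{g\in\mathcal G(X)}L_g\quad(p=2),$$
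where the unmarked tensor products are over $k[t]$. The algebra $D(W)$ is a tensor product of algebras $k[u]/(u^h)$. Their periodic resolutions make $\mathcal M_X$ an explicit complex, finite-dimensional in each weight.

**Theorem A.** *For $n,i\ge1$,*
$$H_i(\exp_nX;k)\cong H_{n,i}(\mathcal M_X)\oplus H_{n-1,i}(\mathcal M_X).$$
*In particular, these groups depend only on the ring $H^*(X;k)$. For $p=2$ they depend only on the mod 2 Betti numbers of $X$.*

**Theorem B.** *Suppose that $p=2$, or that all products in $\tilde H^*(X;k)$ vanish. For $c\ge1$ put*
$$\Pi_c=\prod_{g\in\mathcal G(X),\ c\le w}A_gB_g\prod_{g\in\mathcal G(X),\ w<c\le(h-1)w}B'_g .$$
*Then*
$$\sum_{n\ge1}\sum_i\dim\tilde H_i(\exp_nX;k)\,z^nq^i=\frac{1+z}{1-z}\sum_{c\ge1}\frac{1-z^c}{1+qz^c}\,(\Pi_c-\Pi_{c+1}).$$
*For arbitrary $X$ and $p$, the right side is a coefficientwise upper bound.*

Taking $\mathcal G(X)=\mathcal G_d$ gives the mod $p$ homology of $\exp_nS^d$ for all $n$, $d$ and $p$.

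**Theorem C.** *Let $p$ be odd. Let $M$ be the interior of a compact connected triangulable manifold of even dimension $d>0$, with possibly empty boundary and with orientation system $\mathcal O$ over $k$. Put $V=H_c^*(M;\mathcal O)^\vee$ in weight 1 and $W=H_c^*(M;k)^\vee$ in weight 2. Let $D(W)\to D(V)$ be the map of divided power algebras that extends*
$$\delta:W\to V\otimes V\to D(V),$$
*the dual of the cup product followed by multiplication. Then*
$$\bigoplus_{n\ge0}H^{nd-*}(C_n(M);k)\cong\operatorname{Tor}^{D(W)}(D(V),k)\otimes U,$$
*where $n$ is the weight, and the bigraded vector space $U$ has Poincaré series*
$$\prod_{m\ge1}\prod_{g\in\mathcal G_m^+}A_g^{\dim V_m}B_g^{\dim W_m}.$$

Thus, for closed orientable $M$, the mod $p$ Betti numbers of $C_n(M)$ depend only on the ring $H^*(M;\mathbb F_p)$. The Steenrod operations and Massey products of $M$ play no role. Section 7 writes out the complex for all closed orientable surfaces and evaluates it for the torus $T$.

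**Theorem D.** *Let $p$ be odd and put $s=zq$. Then*
$$\sum_{n,i}\dim H_i(C_n(T);\mathbb F_p)z^nq^i=(P_0-\Delta_p)\prod_{j\ge1}\frac{1+z^{2p^j}q^{2p^j-1}}{1-z^{2p^j}q^{2p^j-2}},$$
*where $\Delta_p=0$ for $p\ge5$, and*
$$P_0=\frac1{1-z}\left(1+\frac{(2+q)s(1-s+s^2)+zs^2(2-s)}{(1-s)(1-s^2)}\right),\qquad\Delta_3=\frac{(1+q)z^6q^4}{1-z^3}.$$

For $n/2<m\le n$, put $G_{n,2m}=\mathbb Z/\gcd\{\binom mj:1\le j\le n-m\}$. For $m=n$ this means $\mathbb Z$. Put $G_{n,i}=0$ in all other cases.

**Theorem E.** *There is an isomorphism*
$$\tilde H_i(\exp_nS^2;\mathbb Z)\cong G_{n,i}\oplus G_{n-1,i}\oplus T_{n,i},$$
*where $T_{n,i}$ is a finite direct sum of groups of prime order.*

Theorem B and the universal coefficient theorem determine $T_{n,i}$, so this gives the complete integral homology of $\exp_nS^2$.

**Theorem F.** *Let $n,d\ge2$. Let $Q$ be the least prime power with $Q\ge n/2$, allowing $Q=1$. If $X$ is a $(d-1)$-connected finite complex, then $\exp_nX$ is $\min(2Q+d-3,\ n+2d-4)$-connected. The space $\exp_nS^d$ is not $(2Q+d-2)$-connected.*

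So the bound of [MS] is attained by $S^d$ exactly when $n$ is twice a prime power. When $d>2Q-n$, the connectivity of $\exp_nS^d$ is exactly $2Q+d-3$.

The isomorphisms in Theorems A and C are additive and depend on choices. For $d\ge3$, our results determine the rank and the number of cyclic $p$-primary summands of $H_i(\exp_nS^d;\mathbb Z)$, but not the orders of those summands.

### 1.4. Method

Randal-Williams [RW] presented the one-point compactifications of the spaces $C_n(M)$ as a derived quotient of one free commutative monoid by another. He deduced Knudsen's rational formula. He also suggested, without pursuing it, combining this presentation with the homology of symmetric products over other rings.

We use a linear version of his presentation, with relations $\xi^2=0$. We observe that the deformed relations $\xi^2=t\xi$ describe finite subset spaces (§2). Two facts then permit the calculation in characteristic $p$. The resulting differential Tor can be computed on homology (§3), and Cartan's additive operations vanish on products of classes of positive degree (§4).

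## 2. Simplicial rings of subsets

For a simplicial commutative ring $R$, the normalized chains $NR$ form a graded-commutative dg algebra under the shuffle product. Its homology is $\pi_*R$. Functors of modules are applied levelwise. They preserve simplicial homotopies [Do].

### 2.1. Finite subsets

The functor $\exp_n$ preserves homotopies and commutes with geometric realization [MS, Tu2]. We may therefore take $X$ to be a finite pointed simplicial set. As in [Mo], let $\overline{\exp}_nX$ be the quotient of $\exp_nX$ by the subspace of subsets that contain the basepoint. Let $\overline{\exp}_0X$ be a point.

Write $\tilde{\mathbb Z}[X]$ for the reduced linearization, with generators $\xi_x$ and $\xi_*=0$. Give $\xi_x$ weight 1, and define a simplicial ring
$$\mathcal E(X)=\operatorname{Sym}(\tilde{\mathbb Z}[X])[t]\big/(\xi_x^2-t\xi_x).$$

In weight $n$ and simplicial level $m$, it has the basis $t^{n-|F|}\prod_{x\in F}\xi_x$, where $F\subset X_m\setminus\{*\}$ and $|F|\le n$. A simplicial operator sends the basis element of $F$ to that of its image, or to zero if the image contains $*$. Hence the weight $n$ part is
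$$\mathcal E(X)_n=\mathbb Z\,t^n\oplus\tilde{\mathbb Z}[\overline{\exp}_nX].\tag{1}$$

**Lemma 2.1.** *For $i>0$ and any coefficients,*
$$H_i(\exp_nX)\cong H_i(\overline{\exp}_nX)\oplus H_i(\overline{\exp}_{n-1}X).$$

*Proof.* Add a disjoint basepoint to $X$. By (1), $\mathcal E(X_+)_n=\mathbb Z\,t^n\oplus\mathbb Z[\exp_nX]$. The old basepoint now gives a nonzero generator $\xi_*$. Make the linear change of variables $t'=t-2\xi_*$ and $\xi'_x=\xi_x-\xi_*$. Then
$$\xi_*^2+t'\xi_*=-(\xi_*^2-t\xi_*),\qquad (\xi'_x)^2-t'\xi'_x=(\xi_x^2-t\xi_x)-(\xi_*^2-t\xi_*).$$
Thus, writing $\mathcal E(X)$ in the primed variables,
$$\mathcal E(X_+)\cong\mathcal E(X)[\xi_*]/(\xi_*^2+t'\xi_*)=\mathcal E(X)\oplus\xi_*\mathcal E(X).$$
Take the weight $n$ parts. ∎

Put $R=\operatorname{Sym}(\tilde{\mathbb Z}[X])[t]$. Let $S$ be another copy of $\operatorname{Sym}(\tilde{\mathbb Z}[X])$, with generators $y_x$ of weight 2. Define
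$$\phi:S\to R,\qquad \phi(y_x)=t\xi_x-\xi_x^2.\tag{2}$$
Then $\mathcal E(X)=R\otimes_S\mathbb Z$.

The ring $R$ is levelwise free over $S$, on the monomials that are squarefree in the $\xi_x$. So the bar construction $B(R,S,\mathbb Z)$ is levelwise a resolution of $\mathcal E(X)$. The Eilenberg–Zilber shuffle map then gives
$$\pi_*(R\otimes_S\mathbb Z)\cong\operatorname{Tor}^{NS}(NR,\mathbb Z).\tag{3}$$
The same holds over $k$. We will repeatedly use that differential Tor is invariant under quasi-isomorphisms of the algebra and of the module.

### 2.2. Configurations

Let $M$ be as in Theorem C. Let $(K,\partial K)$ be the pair of simplicial sets given by an ordered triangulation of the compact manifold. Each simplex $x$ has an orientation line $\mathcal O_x$, with a generator $\xi_x$ defined up to sign.

Let $\mathcal V$ and $\mathcal W$ be the simplicial vector spaces of relative chains of $(K,\partial K)$ with coefficients in $\mathcal O$ and $k$. Their homotopy groups are $V$ and $W$. The diagonal $y_x\mapsto\xi_x\otimes\xi_x$ is a well-defined map $\mathcal W\to\mathcal V\otimes\mathcal V$, and it induces the dual of the cup product. It gives a map
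$$\phi:S=\operatorname{Sym}\mathcal W\to R=\operatorname{Sym}\mathcal V,\qquad\phi(y_x)=\xi_x^2.\tag{4}$$

**Lemma 2.2.** *For the map (4), the part of $\operatorname{Tor}^{NS}(NR,k)$ in bidegree $(n,i)$ is $H^{nd-i}(C_n(M);k)$.*

*Proof.* Again $R$ is levelwise free over $S$, so the Tor group is $\pi_*(R\otimes_Sk)$. In weight $n$ and level $m$, this quotient is the sum of the lines $\bigotimes_{x\in F}\mathcal O_x$ over all $n$-element subsets $F\subset K_m\setminus\partial K_m$.

Let $Z\subset SP^nK$ be the subcomplex of multisets that have a repeated point or a point in $\partial K$. The assignment $\{x_1,\dots,x_n\}\mapsto\mathcal O_{x_1}\otimes\dots\otimes\mathcal O_{x_n}$ is a local system on $SP^nK$, because permuting equal points acts trivially on this line. The weight $n$ part of $R\otimes_Sk$ consists of the relative chains of $(SP^nK,Z)$ with these coefficients.

Its homology is therefore the twisted Borel–Moore homology of $|SP^nK|\setminus|Z|=C_n(M)$. Since $d$ is even, the local system restricts to the orientation system of $C_n(M)$. Apply Poincaré duality. ∎

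## 3. Passing to homology

In this section, algebras are over $k$ and are weight-graded, with weight zero part $k$. Call a graded-commutative algebra *free truncated* if it is a tensor product of algebras of the following two kinds, on homogeneous generators $u$ of positive weight:

- $k[u]$, with $u$ of degree 0;
- $k[u]/(u^h)$, with $u$ of positive degree, where $h=2$ in odd degree and $h=p$ in even degree.

**Lemma 3.1.** *Let $R$ be a simplicial commutative $k$-algebra, and let $E$ be free truncated with zero differential. Any assignment of cycles in $NR$ to the generators of $E$ that preserves bidegrees extends uniquely to a map of dg algebras $E\to NR$.*

*Proof.* By graded commutativity, it suffices to show that $a^p=0$ for $a\in N_mR$ with $m>0$. The $p$-fold shuffle product is a signed sum over ordered partitions of a $pm$-element set into $p$ blocks of size $m$. The cyclic group of order $p$ acts freely on these partitions by rotating the blocks.

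The terms in one orbit are equal. Indeed, $R$ is commutative, and rotation does not change the sign in $k$: for odd $p$ it is an even permutation. So each orbit contributes zero. ∎

**Proposition 3.2.** *Let $\phi:S\to R$ be a map of simplicial commutative $k$-algebras. If $\pi_*S$ and $\pi_*R$ are free truncated, then*
$$\operatorname{Tor}^{NS}(NR,k)\cong\operatorname{Tor}^{\pi_*S}(\pi_*R,k).$$

*Proof.* Choose cycles representing the generators. By Lemma 3.1, they define quasi-isomorphisms of dg algebras $\rho_S:\pi_*S\to NS$ and $\rho_R:\pi_*R\to NR$. Consider the two maps
$$f_0=N\phi\circ\rho_S,\qquad f_1=\rho_R\circ\phi_*$$
from $\pi_*S$ to $NR$. The two sides of the proposition are $\operatorname{Tor}^{\pi_*S}(NR,k)$, computed using $f_0$ and $f_1$ respectively.

The path object $R^{\Delta^1}$ is a simplicial commutative $k$-algebra. Its two evaluations to $R$ are weak equivalences, with a common section $\mathrm{const}$. The map $R^{\Delta^1}\to R\times R$ is a Kan fibration, so it is surjective on normalized chains in positive degrees.

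For each generator $u$ of $\pi_*S$, write $f_1(u)-f_0(u)=\partial b$, and lift $(0,b)$ to $\tilde b\in N(R^{\Delta^1})$. The cycle $\mathrm{const}(f_0(u))+\partial\tilde b$ evaluates to $(f_0(u),f_1(u))$. By Lemma 3.1, these cycles define a dg algebra map $\pi_*S\to N(R^{\Delta^1})$ that lifts both $f_0$ and $f_1$. Both Tor groups are therefore isomorphic to $\operatorname{Tor}^{\pi_*S}(N(R^{\Delta^1}),k)$. ∎

## 4. Cartan's operations

For $m\ge1$, put $H(m)=\pi_*\operatorname{Sym}(\tilde k[S^m])$, and let $\iota$ be its fundamental class.

A class $x\in\pi_mR$ is a homotopy class of linear maps $\tilde k[S^m]\to R$. It therefore determines a map $H(m)\to\pi_*R$, written $\theta\mapsto\theta(x)$, which is natural in $R$. If $\theta$ has weight $w$, then
$$\theta(rx)=r^w\theta(x)\qquad(r\in\pi_0R).\tag{5}$$
The coproduct $\theta\mapsto\theta(\iota\otimes1+1\otimes\iota)$ makes $H(m)$ a bigraded Hopf algebra. Let $P_m$ be its space of primitives. For $\theta\in P_m$, the operation $x\mapsto\theta(x)$ is additive.

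For pointed sets $Y$, the rule $y\mapsto1+\xi_y$ gives a natural isomorphism $k[SP^\infty Y]\cong\operatorname{Sym}(\tilde k[Y])$. By the Dold–Thom theorem,
$$H(m)=H_*(K(\mathbb Z,m);k).$$
This identifies the coproducts as well. Indeed, the topological diagonal is a map of simplicial algebras, and it sends the bottom class $\iota$ to $\iota\otimes1+1\otimes\iota$.

We use the following classical facts.

1. The homotopy groups of a simplicial commutative ring have natural divided powers $\gamma_j$ on classes of positive even degree [Ca, Ri].
2. The algebra $H^*(K(\mathbb Z,m);k)$ is free graded-commutative on the admissible Steenrod operations indexed by $\mathcal I_m$, applied to the fundamental class [Ca, Se]. For $p=2$ this means polynomial, except that it is exterior when $m=1$.
3. Giving the generator indexed by $I$ the weight $p^{\ell(I)}$ yields the bigraded Poincaré series of $H(m)$. This is the calculation of the homology of symmetric products of spheres [Na, Mi].
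4. The homology suspension $\sigma:\tilde H_{m+r}(K(\mathbb Z,m))\to\tilde H_{m+r+1}(K(\mathbb Z,m+1))$ is bijective when $m$ is large compared with $r$.

**Lemma 4.1.** *There is an isomorphism $H(m)\cong\bigotimes_{g\in\mathcal G_m}k[u_g]/(u_g^h)$, where $u_g$ has bidegree $(w,i)$.*

*If $p$ is odd, then $H(m)=D(P_m)$. In this case $P_m$ has a basis $\theta_I$, $I\in\mathcal I_m$, of bidegrees $(p^{\ell(I)},\deg I)$, and we may take $u_{(I,j)}=\gamma_{p^j}(\theta_I)$, with $u_{(I,0)}=\theta_I$.*

*Proof.* Let $p$ be odd. The coproduct of $H(m)$ preserves divided powers by naturality, so $D(P_m)\to H(m)$ is a map of Hopf algebras. The primitives of the source are $P_m$. The map is therefore injective on primitives, and hence injective [MM].

The space $P_m$ is dual to the indecomposables of the free algebra in Fact 2. So source and target have the same dimension in each degree, and the map is bijective. Fact 3 gives the bidegrees. Finally, use $\Gamma(\theta)=\bigotimes_jk[\gamma_{p^j}\theta]/((\gamma_{p^j}\theta)^p)$.

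For $p=2$, all squares in positive degree vanish by the proof of Lemma 3.1. Borel's structure theorem [MM] shows that $H(m)$ is exterior. Its generators can be chosen bihomogeneous by lifting a basis of the indecomposables. Their bidegrees follow from Fact 3 and the identity $(1-a)^{-1}=\prod_j(1+a^{2^j})$. ∎

A simplicial vector space $\mathcal V$ with finite-dimensional homotopy $V$ is homotopy equivalent to a sum of copies of the $\tilde k[S^m]$. Choosing a homogeneous basis $\{x\}$ of $V$ gives
$$\pi_*\operatorname{Sym}\mathcal V=\operatorname{Sym}(V_0)\otimes\bigotimes_{|x|>0}H(|x|).\tag{6}$$
This algebra is free truncated. Its generators of positive degree are the classes $u_g(x)$.

Vanishing statements like the next one go back to work of Cartan, Bousfield and Dwyer; see [Dw] for $p=2$. We give a direct proof.

**Lemma 4.2.** *Let $p$ be odd, and let $\theta\in P_m$ have weight $w>1$. If $a\in\pi_rR$ and $b\in\pi_sR$, with $r,s>0$ and $r+s=m$, then $\theta(ab)=0$.*

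*Proof.* Put $F(Y)=\operatorname{Sym}^w\tilde k[Y]$, and consider the natural map
$$\mu:F(Y\wedge Y')\to F(Y)\otimes F(Y'),\qquad \prod_j\xi_{y_j\wedge y_j'}\mapsto\prod_j\xi_{y_j}\otimes\prod_j\xi_{y_j'}.$$
By naturality, we may take $a$ and $b$ to be the fundamental classes in $H(r)\otimes H(s)$. Then $\theta(ab)=\mu_*\theta$, with $Y=S^r$ and $Y'=S^s$. Since $\theta(ab)$ is additive in $b$, this class lies in $H(r)\otimes P_s$.

Homology suspension is induced by the maps
$$\tilde k[S^1]\otimes F(Y)\to F(S^1\wedge Y),\qquad \xi_c\otimes\prod_j\xi_{y_j}\mapsto\prod_j\xi_{c\wedge y_j}.$$
It preserves weight. The formulas show that $\mu$ commutes with suspension in either variable. Hence
$$(1\otimes\sigma^N)\mu_*\theta=\pm\mu_*(\sigma^N\theta).$$

Take $N$ large. By Fact 4, the class $\sigma^N\theta\in\pi_*F(S^r\wedge S^{s+N})$ is the $(r-1)$-fold suspension, in the first variable, of a class $\theta'\in\pi_*F(S^1\wedge S^{s+N})$. But $\pi_*F(S^1)=0$, because $H(1)=\Lambda(\iota)$ and $w>1$. Thus $\mu_*\theta'=0$, and so $(1\otimes\sigma^N)\mu_*\theta=0$.

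It remains to see that $\sigma^N$ is injective on $P_s$. A nonzero primitive annihilates decomposable cohomology classes, so it pairs nontrivially with one of the generators in Fact 2. These generators are stable operations on the fundamental class, so they lie in the image of the dual of $\sigma^N$. This proves injectivity, and hence $\mu_*\theta=0$. ∎

## 5. The main theorems

### Proof of Theorem C

By Lemma 2.2, (6) and Proposition 3.2, we must compute $\operatorname{Tor}^{\pi_*S}(\pi_*R,k)$ for the map (4). Lemma 4.1 gives
$$\pi_*R=D(V)\otimes D(V^+),\qquad\pi_*S=D(W)\otimes D(W^+).$$
Here $V^+$ has basis $\theta_I(x)$, where $x$ runs over the basis elements of $V$ of positive degree and $I$ is nonempty. The space $W^+$ is defined in the same way.

The map $\phi_*$ preserves divided powers, and for $y\in W$ it satisfies
$$\phi_*y=\delta y,\qquad\phi_*\theta_I(y)=\theta_I(\delta y).$$

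Suppose first that $V_0=0$. Then $\delta y$ is a sum of products of classes of positive degree. By additivity and Lemma 4.2, $\phi_*$ kills $W^+$ and its divided powers. The Künneth theorem gives
$$\operatorname{Tor}^{\pi_*S}(\pi_*R,k)=\operatorname{Tor}^{D(W)}(D(V),k)\otimes D(V^+)\otimes\operatorname{Tor}^{D(W^+)}(k,k).\tag{7}$$

If $V_0\ne0$, then $M$ is closed and orientable. In this case $V_0=k\epsilon$ and $W_0=ky_0$, with $\delta y_0=\epsilon^2$. The element $y_0$ is a non-zero-divisor on both $\pi_*S$ and $\pi_*R$. Change of rings gives
$$\operatorname{Tor}^{\pi_*S}(\pi_*R,k)=\operatorname{Tor}^{\pi_*S/(y_0)}(\pi_*R/(\epsilon^2),k),$$
and the same holds for $D(W)$ and $D(V)$.

For $|y|>0$, the class $\delta y$ has the form $\epsilon x$ plus products of classes of positive degree. By (5) and Lemma 4.2, $\theta_I(\delta y)=\epsilon^w\theta_I(x)$ for nonempty $I$, where $w\ge p$. This class and its divided powers vanish modulo $\epsilon^2$. So (7) holds in this case too.

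Finally, $k[u_g]/(u_g^h)$ has Poincaré series $A_g$. For a generator $u$ of bidegree $(2w,i)$, the periodic resolution shows that $\operatorname{Tor}^{k[u]/(u^h)}(k,k)$ has series $B_g$. The last two factors of (7) therefore form the stated space $U$. ∎

### Proof of Theorem A

Work over $k$ with the map (2). By (1), (3), Lemma 2.1 and Proposition 3.2, it suffices to identify $\pi_*R\otimes^{\mathbb L}_{\pi_*S}k$ with $\mathcal M_X$. For $x\in\tilde H_*(X;k)$, write $x'$ for the corresponding class in $\pi_*S$.

Let $p$ be odd. The linear map $\xi_x\mapsto\xi_x^2$ is the reduced diagonal followed by multiplication. Hence $\phi_*x'=tx-\delta x$. Since $X$ is connected, $\delta x$ is a sum of products of classes of positive degree. Additivity, (5) and Lemma 4.2 give $\phi_*\theta_I(x')=t^{p^\ell}\theta_I(x)$ for nonempty $I$. Taking divided powers, we get
$$\phi_*u_g(x')=t^wu_g(x)\tag{8}$$
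for all $g\in\mathcal G^+_{|x|}$.

Thus $\phi_*$ is the tensor product of the stated map $D(W)\to D(V)[t]$ and the one-variable maps (8). The periodic resolution turns each map (8) into the complex $L_g$.

Let $p=2$. The linear map $\xi_x\mapsto\xi_x^2$ is now levelwise squaring. Represent a class of degree $m>0$ by a linear map $a:\tilde k[S^m]\to R$. Its levelwise square is the composite
$$\tilde k[S^m]\longrightarrow\tilde k[S^m]\otimes\tilde k[S^m]\xrightarrow{\,a\cdot a\,}R,$$
and the middle term has $\pi_m=0$. So $\phi_*x'=tx$. By (5), equation (8) holds for every $g\in\mathcal G_{|x|}$, which gives the result. ∎

### Proof of Theorem B

Under either hypothesis, $\mathcal M_X=\bigotimes_{g\in\mathcal G(X)}L_g$.

A *bar of length $c$* is a free $k[t]$-complex on two homogeneous generators, a top $a$ and a bottom $b$, with $\partial a=t^cb$. The tensor product of bars of lengths $c\le c'$ is a sum of two bars of length $c$, because $t^{c'}$ is null-homotopic on the first factor.

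Suppose a complex is the direct sum of $k[t]$ and a family of bars. Define its *$c$-series* to be 1 plus the Poincaré series of the tops and bottoms of all its bars of length at least $c$. By the preceding observation, the $c$-series is multiplicative under tensor products.

The complex $L_g$ is the sum of $k[t]\tau_0$ and the bars
$$u^a\tau_{2r+1}\mapsto\pm t^wu^{a+1}\tau_{2r}\quad(0\le a\le h-2),\qquad \tau_{2r+2}\mapsto t^{(h-1)w}u^{h-1}\tau_{2r+1}.\tag{9}$$
Its $c$-series is $A_gB_g$ for $c\le w$, is $B'_g$ for $w<c\le(h-1)w$, and is 1 otherwise. So the $c$-series of $\mathcal M_X$ is $\Pi_c$.

The bottoms of the bars of length exactly $c$ therefore have series $(\Pi_c-\Pi_{c+1})/(1+qz^c)$. Each such bar has homology $k[t]/(t^c)$, which contributes a factor $(1-z^c)/(1-z)$. Theorem A supplies the factor $1+z$. This proves the formula.

For general $X$ and odd $p$, introduce an auxiliary grading. Give $t$ the grade 0, and give both $u_g(x)$ and $u_g(x')$ the grade $w$. Then $\phi_*$ is the map (8) plus terms of higher grade. This gives a filtration of $\mathcal M_X$, finite in each weight, with associated graded $\bigotimes_{g\in\mathcal G(X)}L_g$. The upper bound follows. ∎

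For example, $X=S^1$ gives the series $(1+z)zq/(1-z^2q^2)$. This agrees with Tuffley's theorem that $\exp_{2r-1}S^1\simeq\exp_{2r}S^1\simeq S^{2r-1}$.

## 6. Connectivity: proof of Theorem F

The space $\exp_nX$ is simply connected by [MS]. By the Hurewicz theorem and the upper bound in Theorem B, it suffices to examine $\bigotimes_{g\in\mathcal G(X)}L_g$ at every prime.

For $I\in\mathcal I_m$, admissibility gives $\deg I\ge m+2(p^\ell-1)$. Since $d\ge2$, every $g\in\mathcal G(X)$ therefore satisfies
$$i\ge2w+d-2.$$
It follows that degree minus weight is at least $d-1$ for $u_g$, and at least $r(d-1)$ for $\tau_r\in L_g$.

A nonzero class of degree $j>0$ and weight $n$ or $n-1$ comes from a bar whose top has degree $j+1$ and weight at least $n$. The decomposition into bars respects the grading by the sum of the indices of the $\tau$'s, which $\partial$ lowers by one. So this top has the bidegree of a monomial $\prod_g u_g^{a_g}\tau_{r_g}$ with $\sum r_g\ge1$. There are two cases.

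- The monomial is a single $\tau_1$. Then $2w\ge n$, so $w\ge Q$ and $j\ge2Q+d-2$.
- We have $\sum(a_g+r_g)\ge2$. Then $j+1\ge n+2(d-1)$.

This proves the connectivity bound.

Now let $X=S^d$, and let $Q$ be a power of $p$. The set $\mathcal G_d$ contains an element with $(w,i)=(Q,2Q+d-2)$. For $d\ge3$, take the smallest admissible sequence of length $\log_pQ$. For $d=2$, take $(\varnothing,\log_pQ)$.

The corresponding $L_g$ is a summand of $\mathcal M_X$, and the classes $t^ru_g$ are nonzero for $0\le r<Q$. By Theorem A, $H_{2Q+d-2}(\exp_nS^d;\mathbb F_p)\ne0$ whenever $Q\le n\le2Q$. Our $n$ lies in this range, since $[n/2,n]$ contains a power of 2. ∎

## 7. Closed surfaces

Let $M$ be a closed orientable surface and let $p$ be odd. The sets $\mathcal G_1^+$ and $\mathcal G_2^+$ are empty, so $U=k$.

Let $\epsilon,a_r,b_r,v$ be the point class, a symplectic basis of $H_1$, and the fundamental class. After rescaling, the images under $\delta$ of a basis of $W$ are
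$$\epsilon^2,\qquad\epsilon a_r,\qquad\epsilon b_r,\qquad\omega=\epsilon v+\sum_r a_rb_r.$$
Write the periodic resolutions in Tate's multiplicative form. Theorem C then says that $\bigoplus_nH^{2n-*}(C_n(M);k)$ is the homology of
$$k[\epsilon]/(\epsilon^2)\otimes\Lambda(a_r,b_r)\otimes\Gamma(v,\tilde a_r,\tilde b_r)\otimes\bigotimes_{j\ge0}\Lambda(e_j)\otimes\Gamma(f_j).$$
The differential is the derivation, compatible with divided powers, given by
$$\partial\tilde a_r=\epsilon a_r,\qquad\partial\tilde b_r=\epsilon b_r,\qquad\partial e_j=\gamma_{p^j}(\omega),\qquad\partial f_j=\gamma_{p^j}(\omega)^{p-1}e_j.$$

### Proof of Theorem D

In this proof $q$ records the cohomological degree, which $\partial$ raises by one. With $s=zq$, the generators have the following bidegrees.

| $\epsilon$ | $a,b$ | $v$ | $\tilde a,\tilde b$ | $e_j$ | $f_j$ |
|---|---|---|---|---|---|
| $qs$ | $s$ | $z$ | $s^2$ | $s^{2p^j}/q$ | $s^{2p^{j+1}}/q^2$ |

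For the torus, $\gamma_2(\omega)=\epsilon vab$ and $\gamma_r(\omega)=0$ for $r\ge3$. So the factors with $j\ge1$ split off with zero differential. Call the remaining complex $C$, and write $e=e_0$ and $f=f_0$. Then $\partial f=\lambda\epsilon vabe$, where $\lambda=2$ for $p=3$ and $\lambda=0$ otherwise.

Put $G=\Gamma(\tilde a,\tilde b)$, $E=\Gamma(v,f)$ and $L=\langle a,b\rangle$. Modulo $\epsilon$, the only nonzero differential of a generator is $\partial e=ab$. Hence
$$H(C/\epsilon C)=\langle1,a,b,ae,be,abe\rangle\otimes G\otimes E.$$

Let $\kappa$ be the Koszul differential $\tilde a\mapsto a$, $\tilde b\mapsto b$. It gives an exact sequence
$$0\to k\to G\xrightarrow{\kappa}L\otimes G\xrightarrow{\kappa}ab\,G\to0.$$
Write $\partial_f$ for the operator $\gamma_r(f)\mapsto\gamma_{r-1}(f)$.

Let $\Phi$ be the connecting map of $0\to\epsilon C\to C\to C/\epsilon C\to0$. It vanishes on the summands indexed by $a$, $b$ and $abe$. For $x\in G\otimes E$ and $l\in L\otimes G\otimes E$, it is given by
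$$\Phi(x+le)=\epsilon\big[(\kappa x-vl)+(\kappa l+\lambda vab\,\partial_fx)e\big].$$

**The case $p\ge5$.** The kernel of $\Phi$ on these pairs $(x,l)$ is parametrized by
$$l=\kappa x',\qquad x=vx'+c,\qquad x'\in G^{>0}\otimes E,\quad c\in E.$$
Let $P_G=(1-s^2)^{-2}$ and $P_E=(1-z)^{-1}(1-z^{2p}q^{2p-2})^{-1}$ be the series of $G$ and $E$. The coimage of $\Phi$ has series
$$P_E\big[(1+2zs^2)P_G-z(P_G-1)-1\big]=P_E\,(P_G-1+zs^4P_G).$$
Therefore $H(C)$ has series
$$P_E\big[(1+qs)(1+2s+2zs^2+zs^3)P_G-(1+q)(P_G-1+zs^4P_G)\big].$$
This simplifies to $P_0/(1-z^{2p}q^{2p-2})$.

**The case $p=3$.** Choose a homogeneous section $\rho$ of $\kappa:L\otimes G\to ab\,G$, and extend it $E$-linearly. The second component of $\Phi$ vanishes exactly when
$$l=\kappa x'-2v\rho(ab\,\partial_fx)$$
for a unique $x'\in G^{>0}\otimes E$. The images of $\rho$ and $\kappa$ in $L\otimes G$ are complementary. So the first component then vanishes exactly when $x=vx'+c$ with $c\in E$ and $v^2\partial_fx=0$.

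Since $v^3=0$, the last condition is $v^2\partial_fc=0$. Compared with the case $\lambda=0$, the kernel is therefore smaller by the coimage of $v^2\partial_f$ on $E$. This coimage has basis $\gamma_{3r}(v)\gamma_j(f)$, with $r\ge0$ and $j\ge1$. So the series of $H(C)$ decreases by $\Delta_3/(1-z^6q^4)$.

In both cases, multiplying by the factors with $j\ge1$ gives the theorem. ∎

Letting $p$ grow shows that $P_0$ is the rational Poincaré series. Theorem D then recovers the result of [IR] that $H_{2p-2}(C_{2p}(T);\mathbb Z)$ has $p$-torsion exactly when $p\ge5$. It also gives two facts not determined there:

- For $p\ge5$, the $p$-primary torsion of $H_*(C_{2p}(T);\mathbb Z)$ is cyclic and lies entirely in degree $2p-2$.
- The first 3-torsion occurs at $n=7$, beginning in $H_4(C_7(T);\mathbb Z)$.

## 8. Integral homology: proof of Theorem E

Work over $\mathbb Z$, with $X=S^2=\Delta^2/\partial\Delta^2$.

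**Step 1: reduction to divided powers.** The linear map $\xi_x\mapsto\xi_x^2$ factors through $\tilde{\mathbb Z}[S^2]^{\otimes2}$, which has $\pi_2=0$. So it is null-homotopic. Extending a homotopy multiplicatively gives a map $S\to R^{\Delta^1}$ whose endpoints are $\phi$ and the map $y_x\mapsto t\xi_x$. We may therefore use the latter map in the Tor group of (3).

The complex $N\operatorname{Sym}^m\tilde{\mathbb Z}[S^2]$ is the reduced chain complex of $SP^mS^2/SP^{m-1}S^2\cong S^{2m}$, and it vanishes above degree $2m$. As $m$ varies, the cycles of degree $2m$ thus form a quasi-isomorphic subalgebra. This subalgebra is the Pontryagin ring $H_*(\mathbb{CP}^\infty)=\Gamma_{\mathbb Z}[x]$. Hence
$$\pi_*\mathcal E(S^2)=\bigoplus_{r\ge0}\operatorname{Tor}_r^{\Gamma[y]}(\Gamma[x][t],\mathbb Z),\qquad\gamma_j(y)\mapsto t^j\gamma_j(x).$$

Now $\operatorname{Tor}_0=\Gamma[x][t]/(t^j\gamma_j(x):j\ge1)$. Since $\gamma_j\gamma_{m-j}=\binom mj\gamma_m$, its weight $n$ part is $\mathbb Z\,t^n\oplus\bigoplus_iG_{n,i}$.

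The groups $\operatorname{Tor}_r$ with $r\ge1$ vanish rationally, because $tx$ is a non-zero-divisor in $\mathbb Q[x,t]$. By Lemma 2.1, it remains to show that their $p$-primary parts are killed by $p$.

**Step 2: a $p$-local complex.** Localize at $p$. Put
$$y_j=y^{p^j}/p^{(p^j-1)/(p-1)}.$$
This is a unit multiple of $\gamma_{p^j}(y)$, and $y_j^p=py_{j+1}$. Define $x_j$ in the same way.

Adjoin to $\Gamma[y]$ exterior variables $e_j$ and divided power variables $f_j$, with $\partial e_j=y_j$ and $\partial f_j=y_j^{p-1}e_j-pe_{j+1}$. Modulo $p$, this is the tensor product of the periodic resolutions. It is finitely generated in each weight, so it resolves $\mathbb Z_{(p)}$ by Nakayama's lemma.

Thus Tor is the homology of $C=\Gamma[x][t]\otimes\bigotimes_j\Lambda(e_j)\otimes\Gamma(f_j)$, with
$$\partial e_j=t^{p^j}x_j,\qquad\partial f_j=t^{(p-1)p^j}x_j^{p-1}e_j-pe_{j+1}.$$
The elements $e_j$ and $f_j$ have Tor-degrees 1 and 2. Write $\partial=\partial'-p\beta$. Here $\partial'$ is divisible by $t$, and $\beta$ is the derivation with $\beta f_j=e_{j+1}$ that vanishes on the other generators.

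**Step 3: the mod $p$ homology.** The complex $C/p$ is the tensor product of the $L_g$ with $g=(\varnothing,j)$, $j\ge0$. Let $\mu$ run over the basis monomials in the variables of index greater than $j$. Define subspaces of $C/(p,t)$ by
$$Y_j=\langle x_j^a\gamma_r(f_j)\mu:1\le a<p,\ r\ge0\rangle,\qquad Y'_j=\langle x_j^{p-1}e_j\gamma_r(f_j)\mu:r\ge0\rangle.$$

Consider a bar $\partial a=t^cb$ from (9) in the $j$th factor. We have $c<p^{j+1}$, whereas $t^{p^{j+1}}$ divides $\partial\mu$ in $C/p$. So $a\mu$ and $t^{-c}\partial(a\mu)$ span a bar of length $c$, whose bottom is congruent to $b\mu$ modulo $t$. Sorting monomials by their first nontrivial factor shows that $C/p$ is the direct sum of these bars and $k[t]$.

Filter $H(C/p)$ by the images of $H(t^NC/p)$. This filtration is finite in each weight. By the decomposition into bars, its $N$th graded piece is
$$k\oplus\bigoplus_{p^j>N}Y_j\oplus\bigoplus_{(p-1)p^j>N}Y'_j.\tag{10}$$

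**Step 4: the Bockstein.** The Bockstein homomorphism preserves this filtration. It induces $-\beta$ on (10), because $\partial'$ raises the power of $t$.

Each $Y_j$ and $Y'_j$ is a $\beta$-subcomplex. It is the tensor product of a space with zero differential, lying in Tor-degree 0 or 1, with the complex
$$\bigotimes_{j'\ge j}\Gamma(f_{j'})\otimes\Lambda(e_{j'+1}).$$
The latter has $\beta$-homology $k$. Consequently the Bockstein homology of $H(C/p)$ is concentrated in Tor-degrees 0 and 1.

A summand $\mathbb Z/p^a$ of $\operatorname{Tor}_r$ with $a\ge2$ would contribute to the Bockstein homology in Tor-degree $r+1$. So there is no such summand when $r\ge1$. ∎

For example, Theorems B and E give the following nonzero reduced homology groups of $\exp_6S^2$, the first case beyond [Tu2]:
$$H_6=\mathbb Z/3,\quad H_7=\mathbb Z/2,\quad H_8=\mathbb Z/4\oplus\mathbb Z/2,\quad H_{10}=\mathbb Z\oplus\mathbb Z/5,\quad H_{12}=\mathbb Z.$$
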